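# Communities cannot be imitated above the reconstruction threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a sparse block model with uninformative degrees, the true partition looks locally like a Markov chain broadcast on a Poisson tree. While the model is contiguous to the Erdős–Rényi graph, that graph also has labelings with these local statistics. We prove that above the reconstruction threshold of the tree no stable algorithm finds one. The class includes local algorithms and polynomials of degree $n^{c}$. The result holds for any number of communities, any community sizes and any positive connectivity matrix, without a large degree limit. We also prove that a reversible Markov chain with positive transitions on a regular tree is not a factor of i.i.d., nor a weak limit of such factors, when it lies strictly inside the reconstruction regime. The earlier obstructions known to us required the Kesten–Stigum bound or an entropy inequality to fail. For two unbalanced communities, our result makes the spinodal curve an algorithmic barrier. The proof shows that the cavity equations are rigid around every labeling with the right local statistics, up to a subspace of sublinear dimension.

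## I. Introduction

The object of this paper is the following random graph.

**Definition 1 (Stochastic block model).** Let $\pi$ be a positive probability vector on $[k]$. Let $W$ be a symmetric matrix with positive entries such that
$$\sum_{a'}W(a,a')\pi(a')=1\quad\text{for all }a.\tag{1}$$
The labels $\sigma_1,\dots,\sigma_n$ are i.i.d. with law $\pi$. Given the labels, each pair $uv$ is an edge independently with probability $dW(\sigma_u,\sigma_v)/n$.

The local limit of this labeled graph is the *broadcast process* on the Poisson($d$) Galton–Watson tree. The root label has law $\pi$, and a child of a vertex labeled $a$ receives label $a'$ with probability $W(a,a')\pi(a')$. Every reversible Markov chain with positive transition probabilities has this form. Reconstruction is *solvable* if the tree and its labels at depth $r$ retain information about the root label as $r\to\infty$. We write $d_{\rm rec}$ for the infimum of the degrees at which this happens.

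Caltagirone, Lelarge and Miolane [1] studied two communities of sizes $p$ and $1-p$ in the large degree limit. They identified $d_{\rm rec}$ with a *spinodal curve*, which lies below the Kesten–Stigum bound when $p<\frac12-\frac1{2\sqrt3}$. Their description relies on a numerically verified conjecture that we do not need. They showed that community detection is impossible below this curve, and they expected it to remain impossible slightly above it. This leaves open what changes on the graph when the curve is crossed.

The cavity method predicts that $d_{\rm rec}$ is a dynamical transition, beyond which equilibrium configurations exist but local procedures no longer produce them [2], [3]. Three kinds of published results support this.

- Reconstruction forces a diverging relaxation time for Glauber dynamics [4].
- Overlap gap arguments limit local algorithms at thresholds that are sharp to leading order at large degree [5], [6].
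- Disorder chaos excludes stable algorithms whose output law is close to the Gibbs measure in transport distance [7], [8].

In the other direction, recent algorithms reach the reconstruction threshold in related models [9], [10].

We prove the negative half of the prediction for stable algorithms, at the exact threshold and under a weak requirement on the output. For $d>d_{\rm rec}$, a stable algorithm cannot produce even one labeling with the correct local statistics.

On regular trees, the corresponding problem is to decide which Markov chains are factors of i.i.d. [11], [15]. To our knowledge two kinds of obstruction were available. One is correlation decay, which applies above the Kesten–Stigum bound [11], [12]. The other consists of entropy inequalities [13], [14]. We show that reconstruction itself is an obstruction.

Our strategy is related to that of Huang and Sellke [16], who proved that stable algorithms miss stable local optima of dense spin glasses. We take from them the idea of following a stable state through correlated instances, together with a correlation inequality. Here stability has to be deduced from reconstruction, and it holds only on average. The main difficulty is to exclude large perturbations supported on small sets of edges. We also adapt Haagerup's splitting of paths in a tree [17], and the last step on regular trees is a form of Popa's transversality argument [18].

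Section II contains the definitions. Sections III and IV state the results for random graphs and for regular trees. Section V studies the cavity recursions on trees, Section VI proves their rigidity on finite graphs, and Section VII deduces the theorems.

## II. Typical labelings and stable algorithms

Let $\mathbb T$ be the Poisson($d$) tree or the $D$-regular tree. Let $\mathbb T_s$ be the component of the root after each edge is kept independently with probability $s$. Thus $\mathbb T_1=\mathbb T$.

**Definition 2 (Typical labeling).** A labeling $\sigma$ of a graph on $n$ vertices is *$m$-typical for $\mathbb T_s$* if the following hold.

- The labeled ball of radius $m$ around a uniform vertex is within $1/m$, in total variation, of the corresponding ball of the broadcast process on $\mathbb T_s$.
- The average degree is within $1/m$ of the mean degree of $\mathbb T_s$.

We use three elementary consequences, valid for any fixed radius once $m$ is large.

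1. Bounded local averages over vertices or directed edges are close to their values on the tree.
2. Few edges have a large ball around them. Hence few edges are near any small set of vertices.
3. If the graph is percolated independently, any given bounded local average is close to its tree value with probability $1-e^{-\Omega(n)}$. To see this, discard the large balls and apply the bounded differences inequality.

An algorithm is a map $\mathcal A_n(G,\omega)\in[k]^n$, where $\omega$ is a random seed. For $G\sim G(n,d/n)$, let $G^\varepsilon$ be obtained by resampling each pair independently with probability $1-e^{-\varepsilon}$.

**Definition 3 (Stable algorithm).** The sequence $\mathcal A_n$ is *$\varepsilon_n$-stable* if the expected Hamming distance between $\mathcal A_n(G,\omega)$ and $\mathcal A_n(G^{\varepsilon_n},\omega)$ is $o(n)$.

Local algorithms of fixed radius are $\varepsilon_n$-stable whenever $\varepsilon_n\to0$. The same is true of a bounded number of sweeps of Glauber dynamics or of message passing.

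If $P$ is a vector-valued polynomial of degree $\Delta$ in the edge indicators, then
$$\mathbb E|P(G)-P(G^\varepsilon)|^2\le2\varepsilon\Delta\,\mathbb E|P(G)|^2 .$$
So polynomials of degree $o(1/\varepsilon_n)$ with $\mathbb E|P|^2=O(n)$, followed by a Lipschitz randomized rounding, are $\varepsilon_n$-stable.

## III. Hardness above the reconstruction threshold

**Theorem 4.** *Let $d>d_{\rm rec}$. There are $m$ and $c>0$ such that every $n^{-c}$-stable algorithm satisfies*
$$\lim_{n\to\infty}\mathbb P\big(\mathcal A_n(G,\omega)\text{ is $m$-typical for the Poisson($d$) tree}\big)=0,\qquad G\sim G(n,d/n).$$

Below the weak recovery threshold, the block model is contiguous to $G(n,d/n)$ [19]. The true labels are typical, so in that range $G(n,d/n)$ has typical labelings with high probability. Theorem 4 therefore describes a search problem that has solutions but defeats stable algorithms.

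By contiguity, the same algorithms also fail on the block model in that range. A posterior sample is typical, so they cannot sample the posterior even at the level of local statistics. For the model of [1], this applies between the spinodal curve and the information-theoretic threshold.

The range can be wide. Take the antiferromagnetic Potts kernel at a large fixed inverse temperature, and let $k$ be large. Contiguity holds for $d\le1.9\,k\log k$ [20]. On the other hand, $d_{\rm rec}\le1.5\,k\log k$: estimate each label recursively by the least frequent estimate among its children.

We do not prove a converse below $d_{\rm rec}$. We also do not treat matrices with zero entries, or general polynomial-time algorithms.

## IV. Factors of i.i.d. on regular trees

**Definition 5.** A random labeling of the $D$-regular tree is a *factor of i.i.d.* if it is a measurable, automorphism-equivariant function of i.i.d. variables attached to the vertices.

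**Theorem 6.** *Let $\mathbb T$ be the $D$-regular tree. Suppose that reconstruction is solvable on $\mathbb T_s$ for some $s<1$. Then the broadcast process on $\mathbb T$ is not a weak limit of factors of i.i.d.*

**Corollary 7.** *The conclusion holds if reconstruction is solvable on $\mathbb T$ for the matrix $sW+(1-s)\mathbf 1\mathbf 1^{\mathsf T}$ for some $s<1$. In particular, it holds for Potts channels and for binary channels with positive entries, at every parameter strictly beyond the reconstruction threshold.*

*Proof.* The noisier process is obtained by broadcasting with $W$ on the edges of a percolation and drawing a fresh label across each closed edge. Revealing the percolation can only help reconstruction. ∎

For Potts channels with at least five states, the reconstruction threshold lies strictly below the Kesten–Stigum bound at large degree [21]. Some hypothesis beyond a nontrivial tail is needed for general processes: the invariant perfect matching of the tree has a nontrivial tail and is a factor of i.i.d. [22].

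## V. Cavity method on trees

From now on, reconstruction is solvable on $\mathbb T_{s_0}$ for some $s_0<1$. For the Poisson tree this is the assumption $d>d_{\rm rec}$. We work on $\mathbb T_s$ with $s\in(s_0,1)$.

The branch behind a directed edge is a Galton–Watson tree with offspring law $\mathrm{Poi}(sd)$ or $\mathrm{Bin}(D-1,s)$. Let $b$ be the mean offspring. The letter $C$ denotes constants depending only on the model and on $s$.

### A. The cavity recursions

For $e=(v,u)$, write $f\to e$ if $f=(w,v)$ with $w\ne u$. If $f=e_0\to\dots\to e_j=e$, then $f$ is *upstream* of $e$ at depth $j$, and $e$ is *downstream* of $f$. The *side edges* of this path are the edges $g\to e_i$ with $g\ne e_{i-1}$, for $1\le i\le j$. The reverse of $e$ is $\bar e$.

Let $[y]$ be a positive vector $y$ normalized to sum to one. Define
$$\ell^0_{(v,u)}=W\mathbf 1_{\sigma_v},\qquad \ell_e^{r+1}=\Psi\big((\ell_f^r)_{f\to e}\big):=W\Big[\pi\prod_{f\to e}\ell^r_f\Big],\tag{2}$$
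where products are coordinatewise.

Then $\ell^r_e=Wx^r_e$, where $x_e^r$ is the posterior law of $\sigma_v$ given the branch and its labels at depth $r$. By backward martingale convergence, $x^r_e$ and $\ell^r_e$ have limits $x_e$ and $\ell_e$, and the limits solve (2).

Let $\alpha$ be the law of $x_e$. By Bayes' rule, given $\sigma_u=a$ the law of $x_e$ is $(Wx)(a)\,\alpha(dx)$. Since reconstruction is solvable, $\ell_e$ is not almost surely equal to its mean $\mathbf 1$.

Let $\mathcal S$ be the closed convex hull of the support of the law of $\ell_e$. The map $\Psi$ sends tuples of points of the support into the support, and it is linear-fractional in each argument. It therefore preserves $\mathcal S$.

Hilbert's projective metric $\mathsf d$ is comparable to the Euclidean metric on $\mathcal S$. By Birkhoff's contraction theorem for positive matrices [23], there is $\theta<1$ with
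$$\mathsf d\big(\Psi((\ell_f)),\Psi((\ell'_f))\big)\le\theta\sum_f\mathsf d(\ell_f,\ell_f').\tag{3}$$

Given messages entering a finite tree, the root posterior is a Gibbs average in which their logarithms act as external fields. Its derivatives with respect to these fields are cumulants. Hence the first and second partial derivatives of the root message, with respect to the entering messages, are bounded by $C$ whatever the tree.

For a path from $f$ to $e$ of length $j$, let $\mathrm{Lip}(f,e)$ be the Lipschitz constant of $\ell_f\mapsto\ell_e$ on $(\mathcal S,\mathsf d)$, with the side messages held fixed. By (3), $\mathrm{Lip}(f,e)\le\theta^j$. By the bound on second derivatives, replacing the side messages $\ell_g$ by $\tilde\ell_g$ changes it by at most
$$C\sum_g\mathsf d(\ell_g,\tilde\ell_g).\tag{4}$$

### B. Linear stability

**Lemma 8.** *For almost every $s\in(s_0,1)$,*
$$\mathbb E\sum_{f\text{ upstream of }e}\mathrm{Lip}(f,e)^2<\infty .$$

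*Proof.* Couple all the percolations of the branch behind $e=(v,u)$ monotonically, and put $q(s)=\mathbb E|x_e|^2$. Increasing $s$ gives more information. So $q$ is nondecreasing, and $q(s+h)-q(s)$ is the mean squared change of $x_e$. Fix a point $s$ where $q'(s)$ is finite.

Let $f$ be an edge, open or closed, whose head $w$ is in the open cluster of $v$. Delete $f$, and condition on the remaining cluster and on the tail $\sigma$-field of its labels. For $y$ in the linear span of $\mathcal S$, put
$$V_fy=\mathrm{Cov}(\mathbf 1_{\sigma_v},y(\sigma_w)).$$
Inserting a message $\ell$ along $f$ changes $x_e$ by $V_f\ell/\langle\ell\rangle$, where $\langle\ell\rangle$ is the conditional mean of $\ell(\sigma_w)$. Since $\langle\ell\rangle$ is bounded above and below, $\mathrm{Lip}(f,e)\le C\|V_f\|$.

Now pass from $s$ to $s+h$. Each closed edge attached to the cluster opens with probability $h/(1-s)$. Keep only part of the new information: for each newly opened edge of depth at most $j$, keep the message computed from the $s$-cluster behind it.

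If $f$ is the only such edge, its message is $\ell=Wx$, where $x$ has conditional law $\langle\ell\rangle\alpha(dx)$. The mean squared change of $x_e$ is then
$$\int\frac{|V_f\ell|^2}{\langle\ell\rangle}\,\alpha(dx)\ge\frac{\|V_f\|^2}{C},$$
because $\int\ell\ell^{\mathsf T}d\alpha$ is positive definite on the span of $\mathcal S$. By Fatou's lemma,
$$q'(s)\ge\frac1{C(1-s)}\,\mathbb E\sum_{f\text{ closed, attached, of depth}\le j}\|V_f\|^2 .$$
The operator $V_f$ does not depend on whether $f$ is open. The corresponding expectation over open edges is therefore $s/(1-s)$ times this one. Let $j\to\infty$. ∎

We fix such an $s$. Call a path of length $B$ a *block*, and give it the weight
$$w(f,e)=\mathrm{Lip}(f,e)+\varepsilon_0 .$$
Put $C_*=(\min\pi)^{-2}(\min W)^{-1}$. By Lemma 8, we can choose $B\ge2$ and then $\varepsilon_0>0$ so that
$$\chi:=\max\Big\{(\theta^B+\varepsilon_0)^2,\ C_*\,\mathbb E\sum_{f\text{ at depth }B}w(f,e)^2\Big\}<1 .$$

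Let $\mathbf w$ be the matrix with $(e,f)$ entry $w(f,e)$ for blocks, and zero otherwise. Put
$$Z_j^+(e)=\sum_f\mathbf w^j(e,f)^2,\qquad Z_j^-(f)=\sum_e\mathbf w^j(e,f)^2 .$$

**Lemma 9.** *For all integers $p\ge1$ and $j\ge0$, $\ \mathbb E(Z_j^\pm)^p\le C_p(j+1)^p\chi^{pj}$.*

*Proof.* Expand the power as a sum over $p$-tuples of paths, and group the tuples by the shape of their union. There are $O_p((j+1)^p)$ shapes.

For a given shape, use the many-to-few formula. It contributes a factor $b$ at each non-branching vertex and a factorial moment of the offspring law at each branching vertex. What remains is an expectation in which the union is a fixed tree, with independent branches attached to it.

The side edges of a block enter at $B$ consecutive vertices. Call the block *free* if none of them is a branching vertex of the union. At most $p^2$ blocks are not free, and we bound their weights by one.

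Condition on the labels at the first and last of these $B$ vertices, in every block. The free blocks become independent, and each pair of end labels has probability at least $1/C_*$. A free block used by $i$ of the paths thus contributes, together with its factor $b^B$, at most
$$\chi\,(\theta^B+\varepsilon_0)^{2(i-1)}\le\chi^i .$$
By reversibility, this applies to both signs. Multiplying over the blocks gives the bound. ∎

## VI. Cavity equations on sparse graphs

The recursion (2) makes sense on any labeled graph. Run it for $r$ steps, and replace each message by its nearest point in $\mathcal S$. Call the resulting vector the *state* $\Phi(\sigma)$.

We index states by all ordered pairs, with the value $\mathbf 1$ on non-edges, and use the norm $\|z\|^2=n^{-1}\sum_e|z_e|^2$. In this section, "typical" means $m$-typical for $\mathbb T_s$.

**Proposition 10 (Rigidity).** *There are arbitrarily small $\delta>0$ for which the following holds. There is a class $\mathcal G$ of graphs, closed under deleting edges, that contains $G(n,d/n)$ and the random $D$-regular graph with high probability. For every large $r$, there are $m$ and $c_0>0$ with this property.*

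*If $G\in\mathcal G$ has $n$ vertices, $n$ is large and $\sigma$ is typical, then there is a subspace $E$ of dimension at most $n^{1-c_0}$ such that every typical $\sigma'$ satisfies*
$$\|\Phi(\sigma')-\Phi(\sigma)\|\le\delta\quad\Longrightarrow\quad\mathrm{dist}\big(\Phi(\sigma')-\Phi(\sigma),E\big)\le\delta/100 .$$

The statement concerns every typical labeling. This is what allows us to apply it to the output of an algorithm.

### A. Good edges

Fix $\xi\in(0,1)$ with $e^{10\xi}\chi^{1/2}<1$. For a large integer $L$, put
$$R=10BL,\qquad N=(b+2)^R,\qquad \nu=\frac1{100BL},\qquad\delta=e^{-KL},$$
where $K$ is a large constant independent of $L$. We choose $K$, then $L$, then a tolerance $\gamma>0$, then $r$, then $m$. We write $\mathrm{err}$ for any quantity bounded by $\gamma$ times a function of $L$.

Let $\mathcal G$ consist of the graphs with these two properties.

- Every set of $t\le\delta^{1/2}n$ vertices spans at most $(1+\nu)t$ edges.
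- At most $\sqrt n$ directed edges have a cycle in their ball of radius $c_1\log n$.

In either random graph, the expected number of $t$-sets violating the first property is at most $(C(t/n)^\nu)^t$. The sum over $t$ tends to zero if $C\delta^{\nu/2}=Ce^{-K/(200B)}\le1/2$, which holds for large $K$. The second property holds with high probability, for a small constant $c_1$, by counting paths. We also take $K$ so large that $N^4\delta\to0$ as $L\to\infty$.

Compute the weights $\mathbf w$ from the state $\ell=\Phi(\sigma)$. A directed edge is *good* for $\sigma$ if:

- **(a)** its ball of radius $R$ is a tree with at most $N$ vertices and degrees at most $L$;
- **(b)** every $f$ within distance $R/2$ satisfies $Z_j^\pm(f)\le e^{\xi L}\chi^j$ for all $j\le L$;
- **(c)** every $f$ within distance $R-1$ satisfies $\mathsf d\big(\ell_f,\Psi((\ell_g)_{g\to f})\big)\le\gamma$.

**Lemma 11.** *With the parameters chosen in the above order, a typical labeling has at most $\delta^3n$ directed edges that are not good.*

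*Proof.* Consider first the tree with its limiting messages. The $p$-th moment of the size of the ball is at most $C_p(b+1)^{pR}$. Degrees have superexponential tails. By Lemma 9,
$$\mathbb P\big(Z_j^\pm>\tfrac12e^{\xi L}\chi^j\big)\le C_p(L+1)^pe^{-\xi pL}\quad\text{for every }p .$$
Take a union bound over the ball, using mass transport and Cauchy–Schwarz. The probability that (a) fails, or that (b) fails with this extra factor $1/2$, decays faster than any exponential in $L$.

As $r\to\infty$, the state converges in probability to the limiting messages, which satisfy (c) exactly. For fixed $r$, goodness is a local property, so typicality transfers the bound to the graph. ∎

### B. Sparse subgraphs

Call a subgraph $\Gamma$ *admissible* if it lies within distance $2BL$ of the good edges and every set of $t$ vertices spans at most $(1+\nu)t$ of its edges. Let $\mathbf w_\Gamma$ retain only the blocks contained in $\Gamma$, with unchanged weights.

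**Lemma 12.** *An admissible $\Gamma$ has a set of "heavy" directed edges with these properties.*

1. *For each $e$, at least one of $e$ and $\bar e$ is heavy.*
2. *For each $f$ and $j\le2BL$, at most four heavy edges lie at distance $j$ downstream of $f$ in $\Gamma$.*
3. *A path of length at most $BL$ in $\Gamma$ has at most one side edge in $\Gamma$ that is not heavy.*

*Moreover, for $j\le L$ the operator norm satisfies*
$$\|\mathbf w_\Gamma^j\|\le L^{O(1)}e^{\xi L}\chi^{j/2}.\tag{5}$$

*Proof.* By the fractional form of Hall's theorem, each edge can divide a unit mass between its endpoints so that no vertex receives more than $1+\nu$. Let $\phi(v,u)$ be the share of $uv$ received by $v$. Call $e$ heavy if $\phi(e)\ge1/3$. This gives 1.

A subtree with $t$ vertices absorbs mass $t-1$ from its own edges. The other edges directed out of it therefore have total $\phi$ at most $1+\nu t$.

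Five edges as in 2 would leave a subtree with at most $10BL$ vertices, giving $5/3\le1.1$. Two side edges as in 3 would give, after reversal, $4/3\le1.1$. Both are impossible.

Let $U$ and $\bar U$ be the coordinate projections onto the heavy edges and onto their reverses. By Cauchy–Schwarz, (b) and property 2,
$$\|U\mathbf w_\Gamma^j\|^2\le4e^{\xi L}\chi^j,\qquad\|\mathbf w_\Gamma^j\bar U\|^2\le4e^{\xi L}\chi^j .$$
Consider a path of $j$ blocks. By property 1, either it ends at a heavy edge, or it starts at a reversed heavy edge, or one of its blocks goes from a heavy edge to a reversed heavy edge. Hence, entrywise,
$$\mathbf w_\Gamma^j\le U\mathbf w_\Gamma^j+\mathbf w_\Gamma^j\bar U+\sum_{i<j}\mathbf w_\Gamma^{j-i-1}\bar U\,\mathbf w_\Gamma\,U\mathbf w_\Gamma^i .$$
Since $\|\mathbf w_\Gamma\|\le L^B$, this proves (5). ∎

### C. Perturbations do not localize

Let $\sigma'$ be typical, and put $\ell'=\Phi(\sigma')$ and $z=\ell'-\ell$. Assume $\|z\|\le\delta$. Put $H_e=\mathsf d(\ell_e,\ell'_e)$, so that $H_e\le C$ and $\|H\|\le C\delta$.

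In this subsection "good" means good for both labelings. An edge is *large* if $H_e>L^{-2}$.

Within distance $2BL$ of a good edge, (3) and (c) give
$$H_e\le\theta\sum_{f\to e}H_f+2\gamma .\tag{6}$$

There is also a version for blocks. Switch the messages at depth $B$ from $\ell$ to $\ell'$ one at a time, in depth-first order. When $f$ is switched, each side message $g$ of the block from $f$ to $e$ equals $\ell_g$ or $\ell'_g$, up to $\mathrm{err}$. Thus
$$H_e\le\sum_{f\text{ at depth }B}\tilde w(f,e)H_f+\mathrm{err},\tag{7}$$
where $\tilde w\le1\le w/\varepsilon_0$ always. A block has at most $BL$ side edges. So by (4), $\tilde w(f,e)\le w(f,e)$ whenever none of them is large.

**Lemma 13.** *Let $e$ be good. Suppose that $\sum_fH_f^2\le e^{3\xi L}$, where $f$ ranges over $e$ and the edges upstream of it at depth at most $2BL$. Then $e$ is not large.*

*Proof.* Suppose that $e$ is large. This upstream tree contains at most $L^4e^{3\xi L}$ large edges. Let $\mathcal B$ consist of the edges of depth at most $BL$ that lie on a path from one of them to $e$. Then $e\in\mathcal B$ and $|\mathcal B|\le L^{O(1)}e^{3\xi L}$.

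If $f\notin\mathcal B$ has depth at most $BL$, its own upstream tree of depth $BL$ contains no large edge. Iterating (7), and using Cauchy–Schwarz and (b),
$$H_f\le(\mathbf w^LH)_f+\mathrm{err}\le e^{2\xi L}\chi^{L/2}+\mathrm{err}.$$

Now iterate (6) from $e$, stopping on leaving $\mathcal B$ or on reaching depth $BL$. At most $L|\mathcal B|$ edges enter $\mathcal B$ from outside, and $\theta^B\le\chi^{1/2}$. Hence
$$H_e\le C\theta^{BL}|\mathcal B|+L|\mathcal B|e^{2\xi L}\chi^{L/2}+\mathrm{err}\le L^{O(1)}e^{5\xi L}\chi^{L/2}+\mathrm{err}<L^{-2},$$
a contradiction. ∎

Let $A$ be the set of good edges $e$ such that $H_f>\delta^{1/2}$ for some $f$ equal to $e$ or upstream of it at depth at most $BL$. Every large good edge belongs to $A$.

Let $\Gamma$ be the union of the balls of radius $2BL$ around the edges of $A$. At most $C\delta n$ edges have $H_f>\delta^{1/2}$. So $\Gamma$ has at most $CN^2\delta n\le\delta^{1/2}n$ vertices, and it is admissible.

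**Lemma 14.** $\|\mathbf 1_AH\|\le o_L(1)\,\delta+\mathrm{err}$.

*Proof.* We first count the edges of $\Gamma$ that are both large and heavy. At most $2\delta^3n$ of them are not good. By Lemma 13, each good one has upstream squared mass greater than $e^{3\xi L}$. By Lemma 12(2), each edge contributes to the upstream masses of at most $4(2BL+1)$ heavy edges. The total count is therefore at most $L^{O(1)}e^{-3\xi L}\delta^2n$.

Call an edge of $\Gamma$ *marked* if it has a large heavy edge upstream in $\Gamma$ at depth at most $B$. Degrees are at most $L$, so the set $M$ of marked edges obeys a bound of the same form.

Starting from $e\in A$, iterate (7) up to $L$ times, stopping at marked edges. On each resulting path, every large side edge is non-heavy. By Lemma 12(3) there is at most one such edge. Thus $\tilde w\le w$ on all blocks of the path but one, and
$$\mathbf 1_AH\le\varepsilon_0^{-1}\Big(\mathbf w_\Gamma^LH+\sum_{j<L}\mathbf w_\Gamma^j(\mathbf 1_MH)\Big)+\mathrm{err}.$$
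By (5), the norm of the right side is at most
$$L^{O(1)}e^{\xi L}\big(\chi^{L/2}+e^{-3\xi L/2}\big)\delta+\mathrm{err}.\qquad∎$$

### D. Proof of Proposition 10

For $e$ good for $\sigma$, consider its message as a function of the messages at depth $BL$ upstream. Let $(Jz)_e$ be the derivative of this function at $\ell$, for increments $z_f$ parallel to $\mathcal S$. Set the other rows of $J$ to zero.

The operator $J$ depends only on $G$ and $\sigma$. By the chain rule, (4) and (c), its $(e,f)$ entry has norm at most $C\mathbf w^L(e,f)$. Also $\|J\|\le CN$.

We estimate $z-Jz$ on three sets of edges.

- **Good edges outside $A$.** Taylor's formula bounds the difference by $C(\sum_fH_f)^2+\mathrm{err}$, with the sum at depth $BL$. Each $H_f$ is at most $\delta^{1/2}$, so this part has norm at most $CN^2\delta^{3/2}+\mathrm{err}$.
- **Edges of $A$.** Lemma 14 bounds $z$, and (5) bounds $Jz$. Both have norm $o_L(1)\delta+\mathrm{err}$.
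- **Edges that are not good.** By Lemma 11, this part has norm at most $CN\delta^{3/2}$.

For $L$ large and $\gamma$ small, we obtain
$$\|z-Jz\|\le\delta/1000.\tag{8}$$

Let $E$ be spanned by the left singular vectors of $J$ with singular value greater than $1/1000$. By (8), $\mathrm{dist}(z,E)\le\delta/500$.

It remains to bound $\dim E$. A forest satisfies the sparsity condition in the definition of admissibility. So by (5), the part of $J$ formed by the paths inside any forest has norm at most $1/2000$, for $L$ large.

Take $p=\lfloor c_2\log n\rfloor$, with $c_2$ small depending on $L$. If the ball of radius $c_1\log n$ around $e$ is a tree, the $(e,e)$ entry of $(JJ^{\mathsf T})^p$ involves only paths in that tree, and has norm at most $2000^{-2p}$. Each of the other entries on the diagonal, at most $\sqrt n$ in number, has norm at most $(CN)^{2p}$. Therefore
$$\dim E\le1000^{2p}\,\mathrm{tr}(JJ^{\mathsf T})^p\le Cn4^{-p}+k\sqrt n\,(1000CN)^{2p}\le n^{1-c_0}.\qquad∎$$

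**Corollary 15.** *For $G\in\mathcal G$ and any vector $y$, the states of typical labelings within $\delta/2$ of $y$ can be covered by $\exp(Cn^{1-c_0})$ balls of radius $\delta/4$ centered at such states.*

*Proof.* Apply Proposition 10 at one of these labelings. Take a $\delta/100$-net of the ball of radius $\delta$ in $E$. Move each net point that is needed to a nearby state. ∎

## VII. Proofs of the main results

### A. Proof of Theorem 4

For probability vectors $x,x'$, put $g(x,x')=x^{\mathsf T}Wx'-1$, and let
$$\kappa=\iint g^2\,d\alpha\,d\alpha .$$
Then $\kappa>0$. Indeed, if $x$ is in the support of $\alpha$ and $\ell=Wx$, then $[\pi\ell]$ is also in the support, as the posterior of a vertex with one child. We have $g(x,[\pi\ell])=\sum_a\pi(a)\ell(a)^2-1$, which vanishes only for $\ell=\mathbf 1$.

Apply Proposition 10 with $\delta$ small compared with $\kappa$ and $1-s$, and with $r$ and $m$ large. Put $c=\min(c_0,1)/2$.

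Suppose that an $n^{-c}$-stable algorithm outputs an $m_1$-typical labeling with probability bounded away from zero along a subsequence. Here $m_1$ is a constant much larger than $m$. By averaging, we can fix the seed so that the algorithm remains stable and succeeds with probability at least some $p>0$.

**Step 1: a long run of successes.** Let $(G_t)_{t\in\mathbb R}$ be the stationary process in which each pair is resampled at rate one, and put $\sigma^t=\mathcal A_n(G_t)$. Let $\tau=-\log s$.

Choose $\varepsilon\in[n^{-c}/2,n^{-c}]$ such that $\tau/\varepsilon$ is an even integer. The algorithm is $\varepsilon$-stable, since the expected Hamming distance in Definition 3 increases with the noise. We observe the process at the times $0,\varepsilon,\dots,Q\varepsilon=I\tau$, where the integer $I$ is a constant chosen below.

Fix a small constant $\zeta>0$. Call a step *successful* if both graphs lie in $\mathcal G$, both outputs are $m_1$-typical, and the outputs differ in at most $\zeta n$ places. The noise operator is positive semidefinite, so a step is successful with probability at least $p^2-o(1)$.

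Restrict the transition kernel to successful steps, and call the result $T$. It is self-adjoint and $Q$ is even. Jensen's inequality for its spectral measure gives, as in [16],
$$\mathbb P(\text{all steps are successful})=\langle1,T^Q1\rangle\ge\langle1,T1\rangle^Q\ge(p^2/2)^Q=e^{-o(n)}.\tag{9}$$

**Step 2: old and new edges.** Let $G'_t$ consist of the edges of $G_t$ that were not resampled during $(t-\tau,t]$. Given $G_t$, this is a percolation with parameter $s$. Let $\Phi_t$ be the state of $\sigma^t$ on $G'_t$.

For a state $y$ on $G'_t$, put $x_v(y)=[\pi\prod_fy_f]$, where $f$ ranges over the edges entering $v$. Write $t_i=i\tau$, and let
$$F_i=G_{t_i}\setminus G_{t_{i-1}},\qquad n'=(1-s)dn/2 .$$

Outside an event of probability $e^{-\Omega(n)}$, a run of successes has the following properties at all observation times.

- **(i)** The labeling $\sigma^t$ is $m$-typical for $\mathbb T_s$ on $G'_t$.
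- **(ii)** Consecutive graphs $G'_t$ differ in at most $\zeta n$ edges, and hence $\|\Phi_{t+\varepsilon}-\Phi_t\|\le\delta/4$.
- **(iii)** We have $|F_i|\le2n'$ and
$$\sum_{uv\in F_i}g\big(x_u(\Phi_{t_i}),x_v(\Phi_{t_i})\big)\ge\tfrac78\kappa n' .$$

Property (i) is fact 3 of Section II. Property (ii) follows from a Chernoff bound and fact 2, when $\zeta$ is small.

For (iii), a Chernoff bound shows that $F_i$ differs from the set of closed edges $G_{t_i}\setminus G'_{t_i}$ in at most $\zeta n$ edges. On the tree, the limiting posteriors at the ends of a closed edge have joint law $(1+g)\,\alpha\otimes\alpha$. Under this law $g$ has mean $\kappa$. Apply fact 3, with $r$ large.

**Step 3: a short description of the run.** Put $y_0=\Phi_0$, which is determined by $G_0'$ and $\sigma^0$.

Suppose that $\|y_t-\Phi_t\|\le\delta/4$. By (ii), $\Phi_{t+\varepsilon}$ is within $\delta/2$ of $y_t$. By Corollary 15, it is within $\delta/4$ of a member $y_{t+\varepsilon}$ of a list of $\exp(Cn^{1-c_0})$ states. This list depends only on $G'_{t+\varepsilon}$ and $y_t$.

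The *advice* consists of $\sigma^0$ and the successive indices in these lists. It takes at most
$$k^n\exp(CQn^{1-c_0})\le(2k)^n$$
values. For each fixed advice, $y_t$ is a function of the graphs $G'_{t'}$ with $t'\le t$. Whenever the construction breaks down, we define it to be the constant state $\mathbf 1$.

**Step 4: the description predicts future edges.** Fix the advice. Then $y_{t_i}$ is determined by the process up to time $t_{i-1}$, together with the later resampling times of the edges of $G_{t_{i-1}}$. Given this information, each pair outside $G_{t_{i-1}}$ belongs to $F_i$ independently with probability $p'=(1-s)d/n$.

Write $g^i_{uv}=g(x_u(y_{t_i}),x_v(y_{t_i}))$. For a small constant $\eta>0$, the variable
$$\Lambda=\prod_{i=1}^I\ \prod_{uv\notin G_{t_{i-1}}}\frac{1+\eta g^i_{uv}\mathbf 1_{\{uv\in F_i\}}}{1+p'\eta g^i_{uv}}$$
is positive and has mean one.

Now consider a run of successes satisfying (i)–(iii), with its correct advice. The average over $v$ of $|x_v(y_{t_i})-x_v(\Phi_{t_i})|$ is $O(\delta)$. Few edges meet a small set of vertices, so for small $\delta$ property (iii) gives
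$$\sum_{uv\in F_i}g^i_{uv}\ge\tfrac34\kappa n' .$$
By typicality, the average of the vectors $x_v(y_{t_i})$ is close to $\pi$. Since $g$ is affine in each argument and $g(\pi,\pi)=0$,
$$p'\sum_{uv\notin G_{t_{i-1}}}g^i_{uv}\le\tfrac14\kappa n' .$$
It follows that
$$\log\Lambda\ge I\big(\tfrac12\eta\kappa-C\eta^2\big)n'\ge Ic_3n,$$
where $c_3>0$ does not depend on $I$.

Choose $I$ with $Ic_3>\log(2k)+1$. By Markov's inequality and a union bound over the advice, such a run has probability at most $e^{-n}$. Adding the exceptional event of Step 2, a run of successes has probability $e^{-\Omega(n)}$. This contradicts (9). ∎

### B. Proof of Theorem 6

Suppose that the broadcast process is a weak limit of factors of i.i.d. It is then a weak limit of factors of finite radius.

Choose $\delta$ small and $r,m$ large in Proposition 10. Then choose a factor of finite radius whose law is very close to the broadcast process. Apply it on a random $D$-regular graph with i.i.d. variables $X$, giving arbitrary labels at vertices whose relevant ball contains a cycle.

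Percolate the graph independently with parameter $s$, and let $\Phi(X)$ be the state of the output on the percolated graph. With high probability, this graph belongs to $\mathcal G$ and the output is $m$-typical for $\mathbb T_s$.

Let $X^t$ be obtained by resampling each variable with probability $t$, and put
$$\rho(t)=\lim_{n\to\infty}\mathbb E\|\Phi(X^t)-\Phi(X)\|^2 .$$
This limit is a local expectation on the tree. It is a polynomial in $t$, and $\rho(0)=0$.

Under the broadcast process, the limiting message has conditional mean $\mathbf 1$ given the percolation, and it is not constant. Hence $\rho(1)$ is bounded below by a positive constant independent of $\delta$, once $r$ is large and the approximation is close. We can therefore choose $t$ with $\rho(t)=\delta^2/2$.

Put $z=\Phi(X^t)-\Phi(X)$. By finite-range dependence, $\|z\|\le\delta$ with high probability. Proposition 10 then gives $\mathrm{dist}(z,E)\le\delta/100$ with high probability. Here $E$ has dimension $o(n)$ and depends only on the graph, the percolation and $X$.

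Condition on these three objects. The covariance matrix of $z$ has bounded operator norm, again by finite-range dependence. The directions in $E$ therefore contribute $o(1)$ to the normalized conditional variance, and
$$\mathbb E\|z-\mathbb E[z\mid X]\|^2\le(\delta/100)^2+o(1).\tag{10}$$
Here and below, the graph and the percolation remain in the conditioning.

Let $P_t$ be the resampling operator, and write $\langle\cdot,\cdot\rangle$ for the inner product associated with $\mathbb E\|\cdot\|^2$. The operator $P_t$ is self-adjoint with spectrum in $[0,1]$. So the left side of (10) equals
$$\langle\Phi,(1-P_t^2)\Phi\rangle\ge\langle\Phi,(1-P_t)\Phi\rangle=\tfrac12\rho(t)+o(1)=\tfrac14\delta^2+o(1).$$
This contradicts (10). ∎
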